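# Polynomial resolvent bounds and the sharp Weyl remainder for non-self-adjoint operators with small random potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the semiclassical operators on $\mathbb R^n$ for which Sjöstrand proved a probabilistic Weyl law under multiplicative perturbations of size $\delta$. We show, in every dimension, that the perturbed resolvent is at most $h^{-C}/\delta$ with high probability. We deduce a Weyl law without Sjöstrand's volume hypothesis. Its remainder for smooth test functions is $O(h^{1-n}\log(1/\delta))$, and we prove that this order is optimal. The results also cover Anderson potentials, including Bernoulli ones.

## 1. Introduction

### 1.1 Setting

Let $m\ge1$ be an order function on $\mathbb R^{2n}$, let $S(m)$ be the class of symbols all of whose derivatives are $O(m)$, and let $\mathrm{Op}$ be the $h$-Weyl quantization. Let $P=\mathrm{Op}(p+hp_1)$, with $p\in S(m)$ independent of $h$ and $p_1$ bounded in $S(m)$. As in [S1], we assume:

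- $|p-z_1|\ge m/C$ for some $z_1\in\mathbb C$.
- $p$ and $p_1$ are even in $\xi$.
- $\Omega\Subset\mathbb C$ is a simply connected domain, not contained in $\Sigma=\overline{p(\mathbb R^{2n})}$, and $\overline\Omega$ contains no limit value of $p$ at infinity.

Then $X=\overline{p^{-1}(\Omega)}$ is compact. We assume it is nonempty and fix an open set $\Omega_0\Subset\Omega$. Throughout, $h$ is sufficiently small.

For a bounded potential $q$, put $G(z)=(P+q-z)^{-1}$, with $\|G(z)\|=\infty$ on the spectrum. Let $\nu$ be $h^n$ times the counting measure of the eigenvalues of $P+q$ in $\Omega_0$, with algebraic multiplicity. The Weyl measure is
$$\mu=(2\pi)^{-n}p_*(1_X\,dx\,d\xi).$$
For a domain $\Gamma\Subset\Omega_0$, let $\gamma_r$ be the $r$-neighbourhood of $\partial\Gamma$.

### 1.2 Previous results

Following Hager [H] and Hager–Sjöstrand [HS], Sjöstrand [S1] considered
$$q=\delta h^{N_0}\chi_0\sum_{0<\vartheta_k\le L}\zeta_k\epsilon_k. \tag{1.1}$$
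Here $\chi_0\in C_c^\infty$ equals 1 near $\pi_xX$. The $\epsilon_k$ are orthonormal eigenfunctions, $h^2\widetilde R\epsilon_k=\vartheta_k^2\epsilon_k$, of a positive elliptic second order operator on a compact manifold containing a neighbourhood of $\operatorname{supp}\chi_0$. The vector $\zeta$ has density proportional to $e^{\Phi}$ on a real or complex ball of radius $R_0\ge1/C$. The quantities $L$, $R_0$ and $|\nabla\Phi|$ are at most $h^{-C}$, and $N_0$ is fixed so that $\|q\|_\infty=O(\delta)$.

He requires $L\gg h^{-c}$ for a suitable $c>0$, $\delta\le h^{N_0+n+1/2}$, and, for some $0<\kappa\le1$,
$$\operatorname{vol}\{|p-z|^2\le t\}=O(t^\kappa)\quad(t\to0),\qquad\text{uniformly for $z$ near }\partial\Gamma. \tag{1.2}$$
Put $\epsilon_0=(h^\kappa+h^n\log\frac1h)(\log\frac1\delta+\log^2\frac1h)$. His Theorem 1.1 states that, for smooth $\Gamma$, small $r$ and $\tilde\epsilon\ge C\epsilon_0$,
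$$|\nu(\Gamma)-\mu(\Gamma)|\le C\Big(\frac{\tilde\epsilon}{r}+r+\mu(\gamma_r)\log\frac1r\Big) \tag{1.3}$$
outside an event of probability at most $r^{-1}h^{-C}e^{-\tilde\epsilon/(C\epsilon_0)}$.

This was extended to compact manifolds [S2], to large eigenvalues [BS], and recently to quantized tori [B]; see also [S3, S4]. The bound in [B] has the form $\tilde\epsilon/r+\mu(\gamma_r)$, but it retains (1.2) and an $\epsilon_0$ at least as large.

For the resolvent, the determinant estimates of [S1] give only $\exp(O(\tilde\epsilon h^{-n}))$. As recorded in [S3], Bordeaux Montrieux obtained polynomial bounds in some one-dimensional cases. I know of no such bound in this setting for $n\ge2$. Discrete coefficient laws were treated in dimension one, under a Poisson bracket condition, in [NV].

### 1.3 New results

Fix a bounded open set $U\supset\pi_xX$ and a number $\Lambda>2\max_X|\xi|$. Call $f\in L^1(\mathbb R^n)$ *band-limited* if $\hat f$ is supported in $\{|\xi|\le\Lambda/h\}$.

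**Definition.** Let $K$ be fixed and $1\le A\le h^{-2K}$. Functions $v_1,\dots,v_D$, with $\|v_k\|_\infty\le1$ and $D\le h^{-K}$, are *$(K,A)$-sampling* if there are functions $w_k$ with $\|w_k\|_1\le h^{-K}$ such that the operator $Sf=\sum_k(\int fv_k)w_k$ has norm at most $A$ on $L^1(\mathbb R^n)$, and
$$\|f\|_1\le\|Sf\|_1+h^{-K}\|f\|_{L^1(U^c)}\quad\text{for all band-limited }f. \tag{1.4}$$

Let $q=q_0+\sum_k\alpha_kv_k$, where the $\alpha_k$ are random and $|\alpha_k|\le1$. Independence is not assumed. The bounded function $q_0$ may depend on finitely many further random variables. Define
$$Q(t)=\max_k\ \mathbb E\,\sup_{c\in\mathbb C}\mathbb P\big(|\alpha_k-c|\le t\ \big|\ \text{all the other variables}\big).$$
The main case is
$$Q(t)\le(t/\delta)^\theta\quad\text{for all }t>0,\qquad\text{with }0<\delta\le h\text{ and fixed }0<\theta\le2. \tag{1.5}$$

**Theorem 1 (resolvent bound).** There is $c_1>0$ such that the following holds. Suppose that $(v_k)$ is $(K,A)$-sampling and $\|q\|_\infty\le c_1A^{-2}$ almost surely. Put $K_1=4K+n+2$. For every $z\in\Omega_0$ and $\ell\ge K_1\log\frac1h$,
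$$\mathbb P(\|G(z)\|>e^\ell)\le CD^2h^{-n}\sum_{i\ge0}(\ell+i)\,Q\big(h^{-K_1}(\ell+i)e^{-\ell-i}\big). \tag{1.6}$$
Under (1.5), the right side is at most $h^{-C}\ell^3(e^{-\ell}/\delta)^\theta$.

Thus, under (1.5) with $\delta\ge e^{-1/h}$, we have $\|G(z)\|\le h^{-C_N}/\delta$ with probability at least $1-h^N$, for every $N$.

**Theorem 2 (Weyl law).** Assume in addition (1.5) and $\|q\|_\infty=O(h)$. Let $\ell\ge C\log\frac1\delta$, with $C$ large. With probability at least $1-e^{-\theta\ell/2}$, the following hold simultaneously.

(a) For all $f\in C_c^2(\Omega_0)$,
$$|\nu(f)-\mu(f)|\le Ch\ell\,\|\Delta f\|_\infty .$$

(b) If $\Gamma\Subset\Omega_0$ is a Lipschitz domain and $\mu(\gamma_t)=O(t^\beta)$ with $0<\beta\le1$, then
$$|\nu(\Gamma)-\mu(\Gamma)|\le C_\Gamma(h\ell)^{\beta/2}.$$

(c) If $\Gamma\Subset\Omega_0$ is a Lipschitz domain satisfying (1.2), then for all small $r>0$,
$$|\nu(\Gamma)-\mu(\Gamma)|\le C_\Gamma\big(h^\kappa\ell/r+\mu(\gamma_r)\big).$$

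To define Anderson potentials, fix a bounded open set $U_1\Supset U$ and a compactly supported function $u$ with $\|u\|_\infty\le1$ and $\int u\neq0$. Put
$$u_y(x)=u\Big(\frac{x-y}{a}\Big),\qquad q=\delta\sum_{y\in a\mathbb Z^n\cap U_1}\omega_yu_y. \tag{1.7}$$

**Proposition 3.** For $0<\delta\le h$, the following potentials satisfy the hypotheses of Theorems 1 and 2, with $A=O(1)$ and with $\delta h^C$ in place of $\delta$ in (1.5):

(i) Sjöstrand's potentials (1.1), where now $L$ need only exceed a fixed constant.

(ii) The potentials (1.7), where $h^C\le a\le ch$ with $c$ small, and the $\omega_y$ are independent, $|\omega_y|\le1$ and $\sup_w\mathbb P(|\omega_y-w|\le t)\le Ct^\theta$.

Any deterministic $q_0$ with $\|q_0\|_\infty=O(h)$ may be added.

Taking $\tilde\epsilon=h^\kappa\ell$ in (c) therefore recovers Sjöstrand's theorem, with $\epsilon_0$ reduced to $h^\kappa\log\frac1\delta$ and with a better probability.

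Parts (a) and (b) do not involve $\kappa$. By (a), the Weyl law holds for every $\Gamma$ with $\mu(\partial\Gamma)=0$ as soon as $h\log\frac1\delta\to0$. For polynomial $\delta$ and $\beta=1$, part (b) improves the error from $h^{\kappa/2}$ to $h^{1/2}$, up to logarithms. For example, if $p=\xi^2+ix$ and $\Gamma$ is the unit disc, (1.3) gives only $h^{3/8}$.

**Theorem 4 (optimality).** Suppose that $\{\operatorname{Re}p,\operatorname{Im}p\}$ is not identically zero on $p^{-1}(\Omega)$, and take $\Omega_0$ large enough. There are $f\in C_c^\infty(\Omega_0)$ and $c,b_0>0$ such that, for $b\ge b_0$, $h<h(b)$, $\delta=h^b$ and *every* $q$ with $\|q\|_\infty\le\delta$,
$$|\nu(f)-\mu(f)|\ge c\,h\log\tfrac1\delta .$$

**Theorem 5 (Bernoulli potentials).** In (1.7), let $a=h^{1+\varepsilon}$ with $\varepsilon>0$, and let the $\omega_y$ be independent with a fixed nondegenerate law on $\{0,1\}$. For every $N$ there is $b$ such that, for $e^{-1/h}\le\delta\le h^b$ and $z\in\Omega_0$,
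$$\mathbb P(\|G(z)\|>h^{-b}/\delta)\le h^N .$$
Conclusions (a)–(c) hold with $\ell=2\log\frac1\delta$, with probability at least $1-Ch^{N-4}$.

The symmetry assumption of [S1] is retained. Optimality of (b) is shown only for $n=1$ and $\beta=1$, in the sense of the remark in Section 6.

**Method and credit.** The main new step is Proposition 6: a large resolvent forces a large Hessian of the log-determinant with respect to the potential. It replaces the iterative construction of a special potential in [S1].

The determinant comes from [HS, S1]. Passing from resolvent bounds to eigenvalues is Girko's Hermitization, used for full random matrix perturbations in [V]. Varying two couplings at a time recalls the a priori bound of Aizenman–Molchanov [AM]. Derivatives of determinants are also used to bound least singular values of Wigner pencils in [Han].

## 2. The determinant

We use the standard semiclassical calculus [DS, Z]. Write $R=O_*(\varepsilon)$ if $\|R\|\le C\varepsilon$ and $\|R\|_{\rm tr}\le C\varepsilon h^{-n}$. Then $\|R\|_{HS}\le C\varepsilon h^{-n/2}$. Operators whose symbols are bounded in the Schwartz space $\mathcal S$ are $O_*(1)$. The transpose $R^t$ refers to the bilinear pairing on $L^2$. Symbols that are even in $\xi$ give operators with $R^t=R$.

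Choose $z_0\in\Omega\setminus\Sigma$ and a conformal coordinate $w$ mapping $(\Omega,z_0)$ to the unit disc and its centre. Choose $0<r_0<r_1<r_2<1$ such that $\Sigma$ misses $\{|w|\le r_0\}$ and $\Omega_0\Subset\Omega_1:=\{|w|<r_1\}$.

Take a smooth radial map of $\{r_0<|w|<1\}$ into $\{r_2\le|w|<1\}$ that is the identity near $|w|=1$, and extend it by the identity outside $\Omega$. Composing it with $p$ gives a symbol $\tilde p$, even in $\xi$. The difference $\tilde p-p$ is supported in $X$, and $\tilde p-z$ is elliptic uniformly for $z\in\Omega_1$. Put
$$J=\mathrm{Op}(\tilde p-p),\qquad \widetilde G=(P+J+q-z)^{-1},\qquad p_z=\frac{p-z}{\tilde p-z}.$$

Fix $c_0>0$ so small that $\widetilde G$ and $G(z_0)$ are uniformly bounded for $\|q\|_\infty\le c_0$ and $z\in\Omega_1$. Let $\widetilde G_0\in\mathrm{Op}\,S(1/m)$ be the value of $\widetilde G$ at $q=0$. Then $\|\widetilde G-\widetilde G_0\|\le C\|q\|_\infty$. The symbol of $\widetilde G_0J$ is $1-p_z+O_{\mathcal S}(h)$, and it is $O_{\mathcal S}(h^\infty)$ away from $X$. Hence
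$$M:=\widetilde G(P+q-z)=1-\widetilde GJ=\mathrm{Op}(p_z)+O_*(h+\|q\|_\infty). \tag{2.1}$$

Let $\Pi=\varphi(hD)$, where $\varphi\in C_c^\infty(\{|\xi|<\Lambda/2\})$ is even and equals 1 near $\pi_\xi X$. Put $B=\Pi\widetilde G_0J$. Then
$$\|\widetilde GJ-B\|\le C\|q\|_\infty+O(h^\infty),\qquad\|1_{U^c}B\|=O(h^\infty). \tag{2.2}$$
The operators $J,\widetilde G,G$ equal their transposes, and the resolvent identity gives
$$T:=G-\widetilde G=\widetilde GJG=\widetilde GJ\widetilde G+(\widetilde GJ)\,G\,(\widetilde GJ)^t. \tag{2.3}$$

The function $F(q,z)=\det M$ is holomorphic in $(q,z)$. Its zeros in $z$ are the eigenvalues of $P+q$, with algebraic multiplicity [S1, §3]. They are discrete because $F(q,z_0)\neq0$. We claim that
$$-Ch^{-n}\log(2+\|G\|)\le\log|F|\le Ch^{-n}. \tag{2.4}$$
The upper bound follows from $\|\widetilde GJ\|_{\rm tr}\le Ch^{-n}$.

For the lower bound, let $\lambda_j$ be the eigenvalues of $H=M^*M$. Then $|F|^2=\prod\lambda_j$ and $\sum|\lambda_j-1|\le Ch^{-n}$. Since $M^{-1}=1+GJ$,
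$$\lambda_j\ge(1+C\|G\|)^{-2}. \tag{2.5}$$
At most $Ch^{-n}$ of the $\lambda_j$ are below $1/2$, and the product of the others is at least $e^{-Ch^{-n}}$. This proves (2.4).

## 3. The Hessian controls the resolvent

Let $\partial_k$ denote the derivative with respect to $q$ in the direction $v_k$.

**Proposition 6.** Let $(v_k)$ be $(K,A)$-sampling and $\|q\|_\infty\le c_1A^{-2}$, with $c_1\le c_0/4$ small enough. If $h^{-K_1}\le\|G(z)\|<\infty$, then
$$\max_{j,k}|\partial_j\partial_k\log F|\ge h^{4K+1}\|G(z)\|^2 .$$

*Proof.* Since $\partial_jM=\widetilde Gv_j\widetilde GJ$ and $M^{-1}\widetilde G=G$,
$$\partial_j\log F=\operatorname{tr}(Gv_j\widetilde GJ)=\operatorname{tr}(Tv_j).$$
Moreover,
$$\partial_kT=-Gv_kG+\widetilde Gv_k\widetilde G=-Tv_kT-Tv_k\widetilde G-\widetilde Gv_kT,$$
and $\|T\|_{\rm tr}\le Ch^{-n}\|G\|$. The kernel of $T$ is symmetric, so
$$\partial_j\partial_k\log F=-m_{jk}+O(h^{-n}\|G\|),\qquad m_{jk}=\iint T(x,y)^2v_j(x)v_k(y)\,dx\,dy. \tag{3.1}$$

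Put $\tau=\|T\|_{HS}\ge\|G\|-C$ and $T_0=BTB^t$. Substituting $G=\widetilde G+T$ in the last term of (2.3) and using (2.2),
$$\|T-T_0\|_{HS}\le\big(C\|q\|_\infty+O(h^\infty)\big)\tau+Ch^{-n/2}\le\frac{\tau}{10A^2}.$$
Here we used $A^2\le h^{-4K}$ and $\|G\|\ge h^{-K_1}$.

Let $f(x,y)=T(x,y)^2$ and $f_0(x,y)=T_0(x,y)^2$. By Cauchy–Schwarz,
$$\|f_0\|_1\ge0.81\,\tau^2,\qquad\|f-f_0\|_1\le0.21\,A^{-2}\tau^2 .$$
Because of the factor $\Pi$ in $B$, the function $f_0$ is band-limited in each variable. By (2.2), its $L^1$ norm outside $U\times U$ is $O(h^\infty)\tau^2$.

Apply (1.4) to $f_0$ in $x$. Then apply it in $y$ to $(S\otimes1)f_0$, which is still band-limited in $y$. This gives
$$\|f_0\|_1\le\|(S\otimes S)f_0\|_1+(1+A)h^{-K}O(h^\infty)\tau^2 .$$
The operator $S\otimes S$ has norm at most $A^2$ on $L^1(\mathbb R^{2n})$. Therefore
$$\tfrac12\tau^2\le\|(S\otimes S)f\|_1=\Big\|\sum_{j,k}m_{jk}\,w_j\otimes w_k\Big\|_1\le h^{-4K}\max_{j,k}|m_{jk}|.$$
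The error in (3.1) is $O(h^{4K+2}\|G\|^2)$, so the proposition follows. ∎

## 4. Proof of Theorem 1

We use Jensen's formula and Landau's lemma [T, §3.9, Lemma α] in the following form. Suppose that $g$ is holomorphic on $|w-w_0|\le4r$, with $|g|\le e^N$ and $|g(w_0)|\ge e^{-N}$, where $N\ge1$. Then $g$ has at most $CN$ zeros $w_l$ in $|w-w_0|\le2r$, and
$$\Big|\frac{g'(w)}{g(w)}-\sum_l\frac1{w-w_l}\Big|\le\frac{CN}{r}\qquad\text{for }|w-w_0|\le r. \tag{4.1}$$

Fix $i\ge0$ and put
$$\mathcal E_i=\{e^{\ell+i}<\|G\|\le e^{\ell+i+1}\},\qquad N=Ch^{-n}(\ell+i),\qquad s=h^{2K+1}e^{\ell+i}.$$
Then $s/N\to\infty$ as $h\to0$, uniformly in $i$ and $\ell$. Let $\mathcal F$ consist of the $2D+1$ functions $F$ and $F\pm\partial_jF$. By (2.4) and Cauchy's estimate, they are bounded by $e^N$ for $\|q\|_\infty\le c_0/2$. Also $|F|\ge e^{-N}$ on $\mathcal E_i$.

**Step 1.** On $\mathcal E_i$ there are $g\in\mathcal F$ and $k$ such that
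$$|g|\ge e^{-N},\qquad|\partial_kg/g|\ge s. \tag{4.2}$$
Suppose not. Given $j$, choose the sign in $g=F\pm\partial_jF$ so that $|g|\ge|F|$ at the potential under consideration. Then, for every $k$,
$$|\partial_k\partial_j\log F|=\Big|\partial_k\frac gF\Big|=\Big|1\pm\frac{\partial_jF}F\Big|\,\Big|\frac{\partial_kg}g-\frac{\partial_kF}F\Big|<4s^2\le h^{4K+1}\|G\|^2 .$$
This contradicts Proposition 6.

**Step 2.** Fix $g$, $k$, and all variables other than $\alpha_k$. Let $Z$ be the set of values $|\alpha_k|\le1$ for which $\|q\|_\infty\le c_1$ and (4.2) holds.

Cover $Z$ by $O(1)$ discs of radius $r=c_0/16$ centred at points of $Z$, and apply (4.1) at each centre. Since $s\gg N$, every point of $Z$ lies within $CN/s$ of one of at most $CN$ zeros. Also
$$CN/s\le t_i:=h^{-K_1}(\ell+i)e^{-\ell-i}.$$
Thus (4.2) has probability at most $CNQ(t_i)$. Summing over $g$, $k$ and $i$ proves (1.6) for the event $\{e^\ell<\|G(z)\|<\infty\}$.

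**Step 3.** The spectrum is discrete, so by Fubini's theorem $\mathbb P(\|G(z)\|=\infty)=0$ for almost every $z$. Hence (1.6) holds on a dense subset of $\Omega_0$. The function $z\mapsto\|G(z)\|^{-1}$ is continuous, and Fatou's lemma extends (1.6) to every $z\in\Omega_0$. The last assertion of the theorem follows by summing the series. ∎

## 5. Proof of Theorem 2

Assume $\|q\|_\infty=O(h)$ and $\ell\ge\log\frac1h$. Put
$$\mathcal L(z)=h^n\log|F(q,z)|,\qquad\mathcal L_0(z)=(2\pi)^{-n}\int_X\log|p_z|\,d\rho,\qquad\rho=(x,\xi).$$
Since $\log|\tilde p-z|$ is harmonic in $z$,
$$\Delta(\mathcal L-\mathcal L_0)=2\pi(\nu-\mu)\quad\text{on }\Omega_0. \tag{5.1}$$
Define
$$k_\ell(w)=\log(1+h/|w|^2)+\ell e^{-|w|^2/h},\qquad E=k_\ell*\mu .$$
Then $E\ge ch$ on $\Omega_0$. The integral of $k_\ell$ over any fixed bounded set is $O(h\ell)$.

**Lemma 7.** If $z\in\Omega_0$ and $\|G(z)\|\le e^\ell$, then $|\mathcal L(z)-\mathcal L_0(z)|\le CE(z)$.

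*Proof.* Put $s=|p_z|^2$. Then $s=1$ outside $X$ and $s\asymp|p-z|^2$ on $X$. Let $e_\rho$ be the normalized Gaussian coherent states, so that $(2\pi h)^{-n}\int|e_\rho\rangle\langle e_\rho|\,d\rho=1$. Set
$$H_0=(2\pi h)^{-n}\int s(\rho)\,|e_\rho\rangle\langle e_\rho|\,d\rho\ \ge0.$$
The Weyl symbol of $H_0$ and the function $\langle\mathrm{Op}(s)e_\rho,e_\rho\rangle$ are Gaussian averages of $s$ at scale $\sqrt h$. Both equal $s+O_{\mathcal S}(h)$. By (2.1),
$$H-H_0=O_*(h),\qquad\langle He_\rho,e_\rho\rangle=s(\rho)+O_{L^1\cap L^\infty}(h).$$
For concave $g$ with $g(1)=0$, Jensen's inequality in an eigenbasis gives the Berezin–Lieb inequalities
$$\operatorname{tr}g(H)\le(2\pi h)^{-n}\!\int g(\langle He_\rho,e_\rho\rangle)\,d\rho,\qquad\operatorname{tr}g(H_0)\ge(2\pi h)^{-n}\!\int g(s)\,d\rho. \tag{5.2}$$

*Upper bound.* The first inequality with $g=\log$ gives
$$2\mathcal L(z)\le(2\pi)^{-n}\int_X\log(|p_z|^2+Ch)\,d\rho+Ch. \tag{5.3}$$
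Hence $\mathcal L\le\mathcal L_0+CE$. Note that (5.3) uses no resolvent bound. It needs only $M=\mathrm{Op}(p_z)+O_*(h)$, with $p_z-1$ bounded in $C^\infty$ and supported in $X$.

*Small eigenvalues.* Put $H_\sigma=(1-\sigma)H_0+\sigma H\ge0$ for $0\le\sigma\le1$. Apply the second inequality in (5.2) to $g(\lambda)=-(2-\lambda/t)_+$, and use min-max together with $\|H_\sigma-H_0\|\le Ch$. For a small fixed $c$ and $h\le t\le2c$, we obtain
$$\#\{j:\lambda_j(H_\sigma)\le t\}\le Ch^{-n}\operatorname{vol}\{\rho\in X:s\le Ct\}. \tag{5.4}$$
Summing over dyadic values of $t$ gives
$$\sum_{\lambda_j(H_\sigma)\le c}\frac h{\lambda_j(H_\sigma)+h}\le Ch^{-n}\int_X\frac{h}{s+h}\,d\rho\le Ch^{-n}E(z). \tag{5.5}$$

*Lower bound.* Take $g(\lambda)=\log\frac{\lambda+h}{1+h}$. By (5.2), $h^n\operatorname{tr}g(H_0)\ge2\mathcal L_0-Ch$. Next,
$$\Big|\frac d{d\sigma}\operatorname{tr}g(H_\sigma)\Big|=\big|\operatorname{tr}\big((H_\sigma+h)^{-1}(H-H_0)\big)\big|\le Ch^{-n}E(z).$$
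To see this, use (5.5) and the operator norm of $H-H_0$ on the spectral subspace $H_\sigma\le c$, and use the trace norm of $H-H_0$ on its complement. Thus $h^n\operatorname{tr}g(H)\ge2\mathcal L_0-CE$. Finally,
$$\operatorname{tr}g(H)-\log\det H\le\sum_{\lambda_j<1}\log\Big(1+\frac{h(1-\lambda_j)}{\lambda_j}\Big).$$
We split this sum into three parts.

- The terms with $\lambda_j>c$ sum to $O(h^{1-n})$.
- The terms with $h<\lambda_j\le c$ sum to $O(h^{-n}E)$, by (5.5).
- Each term with $\lambda_j\le h$ is $O(\ell)$, by (2.5). By (5.4), these terms sum to at most $C\ell h^{-n}\operatorname{vol}\{s\le Ch\}\le Ch^{-n}E$.

This proves $\mathcal L\ge\mathcal L_0-CE$. ∎

We now show that (a)–(c) hold for any potential with $\|q\|_\infty=O(h)$ such that
$$\operatorname{area}\{z\in\Omega_0:\|G(z)\|>e^\ell\}\le h^4. \tag{5.6}$$
By Markov's inequality, (5.6) fails with probability at most
$$Ch^{-4}\sup_{z\in\Omega_0}\mathbb P(\|G(z)\|>e^\ell). \tag{5.7}$$
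Under the hypotheses of Theorem 2, this is at most $e^{-\theta\ell/2}$ by Theorem 1.

The function $\mathcal L$ is subharmonic on $\Omega_1$, with $\mathcal L\le C$ and $\mathcal L(z_0)\ge-C$ by (2.4). The Riesz representation and Harnack's inequality give $\nu(\Omega_0)\le C$ and $\|\mathcal L\|_{L^2(\Omega_0)}\le C$. Also $\mathcal L_0\in L^2(\Omega_0)$. Use (5.1), with Cauchy–Schwarz on the set in (5.6) and Lemma 7 on its complement:
$$|\nu(f)-\mu(f)|\le C\int|\Delta f|\,E+Ch^2\|\Delta f\|_\infty. \tag{5.8}$$
By Fubini's theorem, $\int_{\Omega_0}E\le Ch\ell$, with no regularity assumption on $\mu$. This proves (a).

For small $r$, choose smooth functions $0\le f_-\le1_\Gamma\le f_+\le1$ that equal $1_\Gamma$ outside $\gamma_{r/2}$ and satisfy $|\Delta f_\pm|\le Cr^{-2}$. Then (5.8) gives
$$|\nu(\Gamma)-\mu(\Gamma)|\le\mu(\gamma_r)+Cr^{-2}\Big(h^2+\int_{\gamma_{r/2}}E\Big). \tag{5.9}$$
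The only geometric property of $\Gamma$ that we use is
$$\operatorname{area}\big(\gamma_r\cap\{|z-w|\le t\}\big)\le Crt\qquad(t\ge r,\ w\in\mathbb C). \tag{5.10}$$

Under (1.2), a dyadic decomposition gives $E\le Ch^\kappa\ell$ near $\partial\Gamma$. This proves (c) for $r\ge h$. For $r<h$, (c) follows from $\nu(\Omega_0)\le C$.

For (b), take $r=\sqrt{h\ell}$. We may assume that $r$ is small, since otherwise the claim is trivial. Let $d(w)=\operatorname{dist}(w,\partial\Gamma)$. For $w\in\operatorname{supp}\mu$, the integral $\int_{\gamma_{r/2}}k_\ell(z-w)\,dz$ is at most $Ch\ell$. If $d(w)>r$, it is at most $Chr/d(w)$, by (5.10) and the bound $k_\ell(w')\le Ch/|w'|^2$ for $|w'|\ge r/2$. So the right side of (5.9) is at most
$$C\mu(\gamma_r)+Ch+\frac{Ch}r\int_{d>r}\frac{d\mu}{d}\ \le\ Cr^\beta+Chr^{\beta-2}\log\frac1r\ \le\ Cr^\beta .$$
This proves (b). ∎

## 6. Proof of Theorem 4

We lower the determinant bound by a complex deformation, an idea due to Melin–Sjöstrand [MS].

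**The test function.** Choose $\rho_0\in p^{-1}(\Omega)$ at which the bracket is nonzero. In the conformal coordinate of Section 2, take two smooth, compactly supported, nonnegative radial functions with equal integrals. Let the first be positive at $p(\rho_0)$ and the second be supported in $|w|<r_0$. Their difference is the Laplacian of a compactly supported radial function.

Pulling back gives $f\in C_c^\infty(\Omega)$ with
$$\Delta f=\psi-\psi_0,\qquad\psi,\psi_0\ge0,\qquad\psi(p(\rho_0))>0,\qquad\operatorname{supp}\psi_0\cap\Sigma=\emptyset .$$
Let $\Omega_0$ contain the supports of $f,\psi,\psi_0$. Choose a real $g\in C_c^\infty(p^{-1}(\Omega))$ such that $W=\mathrm{Op}(g)$ has norm at most 1 and
$$c_2:=2\pi\int g\,\psi(p)\,\{\operatorname{Re}p,\operatorname{Im}p\}\,d\rho>0 .$$

**Conjugation.** Let $b\ge2$, $\sigma=\frac b4\log\frac1h$ and $t=\sigma h$. We have $M=1-\widetilde G_0J+O_*(h^b)$. Conjugation by $e^{\sigma W}$ turns the last term into $O_*(h^{b/2})$.

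Expand the conjugate of $1-\widetilde G_0J$ by Taylor's formula in $\sigma$. The $j$-fold commutator with $W$ is $O_*(h^j)$. The remainder of order $j$ is therefore $O_*(t^jh^{-b/2})$, which is $O_*(h)$ for a large fixed $j$. Since $t^2=o(h)$,
$$e^{\sigma W}Me^{-\sigma W}=\mathrm{Op}(p_z-it\{g,p_z\})+O_*(h)=\mathrm{Op}\Big(\frac{p^{(t)}-z}{\tilde p^{(t)}-z}\Big)+O_*(h),$$
where $a^{(t)}=a-it\{g,a\}$. For $h<h(b)$ the constants are independent of $b$.

Conjugation preserves the determinant, so (5.3) holds with this new symbol in place of $p_z$. Integrate it against $\psi$, and put $\Psi=\psi*\log|\cdot|$. Since $\int\psi(z)\log(1+Ch/|w-z|^2)\,dz\le Ch\log\frac1h$ uniformly in $w$,
$$\int\psi\mathcal L\le(2\pi)^{-n}\int_X\big(\Psi(p^{(t)})-\Psi(\tilde p^{(t)})\big)\,d\rho+Ch\log\tfrac1h. \tag{6.1}$$
At $t=0$, the first term on the right equals $\int\psi\mathcal L_0$.

**First variation.** The function $\Psi$ is smooth, and $\partial\bar\partial\Psi=\frac\pi2\psi$. For $a=p$ or $a=\tilde p$, integration by parts gives
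$$\begin{aligned}\frac d{dt}\Big|_{t=0}\int_X\Psi(a^{(t)})&=2\operatorname{Re}\Big(-i\int(\partial\Psi)(a)\{g,a\}\Big)=2\operatorname{Re}\Big(-i\int g\,\{a,(\partial\Psi)(a)\}\Big)\\&=-2\pi\int g\,\psi(a)\{\operatorname{Re}a,\operatorname{Im}a\}.\end{aligned}$$
This equals $-c_2$ for $a=p$. It vanishes for $a=\tilde p$, because $\tilde p$ avoids $\Omega_1$. So (6.1) gives
$$\int\psi(\mathcal L-\mathcal L_0)\le-(2\pi)^{-n}c_2t+Ch\log\tfrac1h .$$

On $\operatorname{supp}\psi_0$ the resolvent is bounded, and Lemma 7 with $\ell=\log\frac1h$ gives $\mathcal L-\mathcal L_0=O(h)$. By (5.1),
$$\nu(f)-\mu(f)\le-(cb-C)\,h\log\tfrac1h .$$
Taking $b_0$ large proves the theorem. ∎

**Remark.** The bound (b) is uniform over domains in a fixed compact subset of $\Omega_0$ that have uniform constants in (5.10) and in $\mu(\gamma_t)=O(t^\beta)$. For $n=1$ and $\beta=1$, the power $h^{1/2}$ in this uniform statement cannot be improved.

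Indeed, take a rectangle near which $\mu$ has density between two positive constants. Along one side place $\asymp h^{-1/2}$ disjoint equilateral triangles, each with $h^{-1}\mu$-mass in $[c,\frac12]$. Eigenvalue counts are integers, so $|\nu-\mu|\ge ch$ on each triangle. Attach to the rectangle those triangles whose discrepancy has the majority sign. Either the rectangle or the enlarged domain then has discrepancy at least $c'h^{1/2}$.

## 7. Proof of Proposition 3

Choose $\phi\in\mathcal S$ with $\hat\phi\in C_c^\infty$ equal to 1 on $|\xi|\le\Lambda$, and put $\phi_h=h^{-n}\phi(\cdot/h)$. Then $f=\phi_h*f$ for band-limited $f$.

### Sjöstrand's model

Put $\lambda=\max_k\|\chi_0\epsilon_k\|_\infty$, $v_k=\chi_0\epsilon_k/\lambda$ and $\alpha_k=\delta h^{N_0}\lambda\zeta_k$. Weyl's law and Sobolev embedding give $D\le h^{-C}$ and $1/C\le\lambda\le h^{-C}$. Since $\|q\|_\infty=O(\delta)$ on the whole ball, $|\alpha_k|\le C\delta\le1$.

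*Sampling.* Take $U$ so that $\chi_0=1$ near $\overline U$. Choose $\chi_1\in C_c^\infty$ equal to 1 near $\overline U$, with $\chi_0=1$ on its support. For $x\in U$ put $g_x(y)=\chi_1(y)\phi_h(x-y)$. This differs from $\phi_h(x-y)$ by $O(h^\infty)$ in the sup norm.

On the manifold, the $g_x$ are uniformly microlocalized in a fixed compact set. For $\chi\in C_c^\infty(\mathbb R)$ equal to 1 on a large interval, $\chi(h^2\widetilde R)$ is a pseudodifferential operator that is microlocally the identity near this set [Z, Ch. 14]. Hence, if $L$ exceeds a fixed constant, the components of $g_x$ with $\vartheta_k>L$ sum to $O(h^\infty)$ in every Sobolev norm.

(If $\widetilde R$ annihilates constants, first make the mean of $g_x$ zero by subtracting a multiple of a fixed bump supported off $\operatorname{supp}\chi_0$.)

Multiplying the expansion by $\chi_0$ gives
$$\phi_h(x-y)=\sum_kc_k(x)v_k(y)+O(h^\infty),\qquad|c_k(x)|\le h^{-C},$$
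uniformly in $x\in U$ and $y\in\mathbb R^n$. Put $w_k=2c_k1_U$. The kernel of $S$ is then $2\cdot1_U(x)\big(\phi_h(x-y)+O(h^\infty)\big)$. So $A=O(1)$, and for band-limited $f$,
$$\|Sf\|_1\ge2\|f\|_{L^1(U)}-\|f\|_1=\|f\|_1-2\|f\|_{L^1(U^c)} .$$
This proves (1.4).

*Concentration.* Given the other coordinates, $\zeta_k$ lies in a disc or interval of radius $\varrho=(R_0^2-\sum_{j\ne k}|\zeta_j|^2)^{1/2}$, and its log-density is $h^{-C}$-Lipschitz. A disc of radius $t$ therefore has conditional probability at most $Ct/\min(\varrho,h^C)$.

By dilation, for $0<\eta<1$,
$$\mathbb P(|\zeta|\le(1-\eta)R_0)\ge(1-\eta)^{2D}e^{-\eta R_0h^{-C}}\ge1-\eta h^{-C'} .$$
If $\varrho<\sqrt t$, then $|\zeta|>(1-t/R_0^2)R_0$, so this event has probability at most $th^{-C}$. The averaged concentration function of $\zeta_k$ is thus at most $h^{-C}\sqrt t$. Rescaling gives $Q(t)\le(t/(\delta h^C))^{1/2}$.

### Anderson potentials

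For $0<a\le a'\le ch$ with $c$ small, and band-limited $f$, we claim that
$$\|f\|_1\le C(a'/a)^n\sum_{y\in a'\mathbb Z^n\cap U_1}\Big|\int fu_y\Big|+2\|f\|_{L^1(U^c)}. \tag{7.1}$$
This holds for any fixed bounded open sets $U\Subset U_1$.

Let $\Theta_h=h^{-n}\langle\cdot/h\rangle^{-n-1}$. If $x$ lies in the cube of side $a'$ centred at $y$, then $f=\phi_h*f$ and the mean value theorem give
$$\Big|a^{-n}\int fu_y-f(x)\int u\Big|\le C\frac{a'}h(\Theta_h*|f|)(x).$$
Integrate over the cube and sum over $y$. The cubes cover $U$. After division by $|\int u|$, the total error is at most $\frac12\|f\|_1$ if $c$ is small. This proves (7.1).

Now take $a'=a$ and $v_y=u_y$. Let the $w_y$ have disjoint supports and a common, sufficiently large constant $L^1$ norm. Then (7.1) gives (1.4). The supports of the $u_y$ have bounded overlap, so $A=O(1)$ and $\|q\|_\infty=O(\delta)$. Independence gives $Q(t)\le C(t/\delta)^\theta$. ∎

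## 8. Proof of Theorem 5

We group the sites into short blocks and use a high moment of each block as a coupling constant. The following lemma uses the Fourier method familiar from Halász's work on the Littlewood–Offord problem.

**Lemma 8.** Fix integers $0\le k\le I$. Let $\omega_0,\dots,\omega_{d-1}$ be independent with the given Bernoulli law, and put $Y_i=\sum_{j<d}\binom ji\omega_j$. For large $d$,
$$\mathbb E\max_l\mathbb P\big(Y_k=l\ \big|\ Y_i,\ i\le I,\ i\neq k\big)\le d^{-k}.$$

*Proof.* For $x\in\mathbb R^{I+1}$, put $\pi_x(j)=\sum_{i\le I}x_i\binom ji$. By Fourier inversion, every atom of $Y=(Y_0,\dots,Y_I)$ has mass at most
$$\int_{[0,1]^{I+1}}\exp\Big(-c\sum_{j<d}\operatorname{dist}(\pi_x(j),\mathbb Z)^2\Big)dx .$$
The set where the sum exceeds $\log^2d$ contributes $O(d^{-\infty})$.

For any other $x$, only $O(\log^2d)$ indices $j$ have $\operatorname{dist}(\pi_x(j),\mathbb Z)\ge2^{-I-2}$. Fix $\lceil C\log^2d\rceil$ disjoint intervals of indices, each of length $d'\asymp d/\log^2d$, with $C$ large. At least one of them contains no such index.

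On that interval, the integers nearest to $\pi_x(j)$ have vanishing differences of order $I+1$, because those differences are integers of modulus less than 1. These nearest integers therefore equal $\pi_{x'}(j)$ for some $x'\in\mathbb Z^{I+1}$. Hence $\sum\pi_{x-x'}(j)^2\le\log^2d$ over the interval.

Let $j_0$ be its first point. By equivalence of norms on polynomials of degree at most $I$, the coefficient of $(j-j_0)^i$ in $\pi_{x-x'}$ is $O(d'^{\,-i-1/2}\log d)$. The map from $x-x'$ to these coefficients is triangular with constant determinant. Summing the resulting volumes over the intervals, every atom of $Y$ has mass at most
$$(\log d)^C\prod_{i=0}^Id^{-i-1/2}.$$

The expectation in the lemma is the sum, over all values of $(Y_i)_{i\ne k}$, of the largest atom of $Y$ with those values. By Hoeffding's inequality, outside an event of probability $O(d^{-\infty})$, each $Y_i$ lies within $d^{i+1/2}\log d$ of its mean. The sum is therefore at most $(\log d)^Cd^{-k-1/2}$. ∎

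We now choose constants in the order $k$, $I$, $b$.

**Step 1: blocks.** Fix open sets $U\Subset U'\Subset U''\Subset U_1$, and put $d=\lfloor h^{-\varepsilon/3}\rfloor$. Then $da/h\le d^{-2}$. For $y\in da\,\mathbb Z^n\cap U''$, the sites $y+jae_1$ with $0\le j<d$ form disjoint blocks. There are $D\le Ca^{-n}$ of them.

Let $\tau$ be translation by $ae_1$, and put $\nabla=\tau-1$. The block at $y$ contributes to $q$ the term
$$\delta\sum_{j<d}\omega_{y+jae_1}\tau^ju_y=\delta\sum_{i<d}Y_{y,i}\nabla^iu_y,\qquad0\le Y_{y,i}\le d^{i+1},$$
with $Y_{y,i}$ as in Lemma 8.

Define $q'$ from $q$ by deleting the terms with $i>I$ and adding $\delta d^{-2I-1}\sum_y\eta_y\nabla^ku_y$. Here the $\eta_y$ are new independent variables, uniform on $[0,1]$. Put $q''=q-q'$. Then
$$\|q'\|_\infty+\|q''\|_\infty\le C\delta d^{I+1},\qquad\|\Pi q''\Pi\|\le C\delta h^{-n}d^{-2I-1}. \tag{8.1}$$
The first bound follows from bounded overlap.

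For the second, let $f_1,f_2$ be unit vectors in $L^2$. The product $g=\Pi f_1\cdot\Pi f_2$ is band-limited, and $\|g\|_\infty\le Ch^{-n}$. Bernstein's inequality gives
$$\Big|\int g\,\nabla^iu_y\Big|\le Ca^nh^{-n}(\Lambda a/h)^i.$$
Multiply by $\delta d^{i+1}$ and sum over $y$ and $i>I$. The added term has sup norm $O(\delta d^{-2I-1})$. This proves (8.1).

**Step 2: sampling.** The family $v_y=2^{-k}\nabla^ku_y$ is $(K,h^{-2K})$-sampling, with $K$ depending only on $k,n,\varepsilon$.

Indeed, let $f$ be band-limited and put $g=(\tau^{-1}-1)^kf$. Apply (7.1) to $g$, with $a'=da$ and the pair $U'\Subset U''$:
$$\|g\|_1\le Cd^n\sum_y\Big|\int fv_y\Big|+C\|f\|_{L^1(U^c)}.$$
Choose an integer $l\asymp1/a$ with $la>\operatorname{diam}U$. Then $\|(\tau^{-l}-1)^kf\|_1\le l^k\|g\|_1$. On $U$, the function $(\tau^{-l}-1)^kf$ equals $\pm f$ plus a combination of values of $f$ outside $U$. Hence
$$\|f\|_{L^1(U)}\le l^k\|g\|_1+2^k\|f\|_{L^1(U^c)}.$$
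Disjointly supported $w_y$ of norm $Cl^kd^n$ now give (1.4).

**Step 3: the resolvent for $q'$.** Write $q'=q_0+\sum_y\alpha_yv_y$, with
$$\alpha_y=2^k\delta\,(Y_{y,k}+d^{-2I-1}\eta_y).$$
The function $q_0$ depends only on the sites outside the blocks and on the $Y_{y,i}$ with $i\le I$, $i\ne k$. By Lemma 8 and the independence of the blocks,
$$Q(t)\le Cd^{-k}\min(1,d^{2I+1}t/\delta)\qquad(t\le\delta).$$
If $b$ is large, then $|\alpha_y|\le1$ and $\|q'\|_\infty\le c_1h^{4K}$, so Theorem 1 applies.

Take $e^\ell=h^{-K_1-3}/\delta$, so that $\ell\le2/h$. The $i$-th argument of $Q$ in (1.6) is then at most $\delta e^{-i/2}$. Hence $G'=(P+q'-z)^{-1}$ satisfies
$$\mathbb P(\|G'\|>e^\ell)\le C_I\,a^{-2n}h^{-n-2}d^{-k}.$$
Fix $k$, depending only on $N,n,\varepsilon$, so that this is $O(h^{N+1})$. This also fixes $K$ and $K_1$.

**Step 4: return to $q$.** Suppose $\|G'\|\le e^\ell$. By (2.2) and (2.3), $G'=BG'B^t+Z$ with
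$$\|Z\|\le C+C\big(\|q'\|_\infty+O(h^\infty)\big)e^\ell .$$
By (8.1), there is an exponent $C_I$, independent of $b$, such that
$$\|G'\|\,\|q''\|_\infty\le h^{-C_I},\qquad\|Zq''\|\le\big(\delta+O(h^\infty)\big)h^{-C_I}.$$
Since $\|B^tq''B\|\le C\|\Pi q''\Pi\|$, we also have
$$\|(BG'B^tq'')^2\|\le Ce^{2\ell}\|\Pi q''\Pi\|\,\|q''\|_\infty\le Ch^{-2K_1-6-n}d^{-I}.$$
Fix $I\ge k$ so that the last expression tends to zero. Then take $b$ large. It follows that $\|(G'q'')^2\|\le\frac12$. Therefore
$$G=(1-G'q'')\big(1-(G'q'')^2\big)^{-1}G'$$
exists and has norm at most $4h^{-C_I}e^\ell\le h^{-b}/\delta$.

This proves the resolvent estimate. Since $h^{-b}/\delta\le\delta^{-2}$, the remaining assertions follow from (5.6) and (5.7) with $\ell=2\log\frac1\delta$. ∎
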